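\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Max}{\widetilde{\max}}

\title[Positive Ricci curvature and holomorphic convexity]{A complete K\"ahler surface with positive Ricci curvature which is not holomorphically convex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct a complete K\"ahler surface with positive Ricci curvature containing a properly embedded copy of $\C$ on which every holomorphic function of the surface is constant. Thus positive Ricci curvature implies holomorphic convexity in no complex dimension greater than one.
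\end{abstract}
\maketitle

\section{\bf Introduction}

This paper is about the Levi problem on complete noncompact K\"ahler manifolds with positive Ricci curvature. Greene and Wu conjectured that such a manifold is holomorphically convex if its sectional curvature is also nonnegative, and Takayama \cite{T} proved this; see \cite[section 5]{NT} for the history. The sectional curvature is used there to produce a plurisubharmonic exhaustion. Once a smooth one exists, negativity of the canonical bundle gives holomorphic convexity, by Ohsawa \cite{O} in dimension two and by Takayama \cite{T} in general. The question remains whether completeness and positive Ricci curvature are enough by themselves.

\begin{definition}
A complex manifold $M$ is holomorphically convex if, for every compact $K\subset M$, the hull
$\widehat K=\{p\in M: |f(p)|\leq \max_K|f|\text{ for all } f\in\mathcal O(M)\}$
is compact.
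\end{definition}

In dimension one the answer is yes, because the manifold is $\C$. In higher dimensions, most of what is known about the complex structure needs maximal volume growth. Under that assumption the manifold is quasi-projective, by Dai--Liu \cite{DL}, after earlier work of Mok \cite{Mok} and Liu \cite{L} with curvature decay. Without it, Liu--Zhu \cite{LZ} found examples with no compactification in dimensions at least three. To our knowledge, holomorphic convexity was open for surfaces.

\begin{theorem}\label{main}
There exist a complete noncompact K\"ahler manifold $M$ of complex dimension two with $Ric>0$, a compact set $K\subset M$, and a closed complex submanifold $\Sigma\subset M$ biholomorphic to $\C$, such that $\Sigma\subset\widehat K$. Every holomorphic function on $M$, and every continuous plurisubharmonic function on $M$, is constant on $\Sigma$.
\end{theorem}

\begin{remark}
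With $Ric\geq 0$ in place of $Ric>0$, there are classical examples. The Ricci flat surfaces of Anderson--Kronheimer--LeBrun \cite{AKL} can contain an infinite chain of $(-2)$-curves. Strict positivity excludes such chains, since by adjunction a compact curve of negative self-intersection must then be a $(-1)$-curve.
\end{remark}

Taking the product with $\C\mathbb P^{n-2}$, we obtain the following.

\begin{cor}
For every $n\geq 2$, there is a complete noncompact K\"ahler manifold of dimension $n$ with $Ric>0$ which is not holomorphically convex and has no continuous plurisubharmonic exhaustion.
\end{cor}

On the way to theorem \ref{main}, we show that infinite chains do occur on orbifolds.

\begin{theorem}\label{orb}
There is a complete toric K\"ahler orbifold surface $X$ with $Ric>0$ which contains an infinite chain of compact rational curves. Its singular points are the nodes of the chain, and each has the form $\{\alpha\beta=Z^n\}/\mu_n$.
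\end{theorem}

Our strategy has two parts. First we solve a real Monge--Amp\`ere equation on compact approximations of $X$. The total volume tends to infinity, and the main task is to keep the solutions from degenerating. This is done by a barrier for one component of the moment map. Then we smooth the singular points one at a time. Each smoothing turns out to have compact support, so no analysis at infinity is needed. The chain becomes the curve $\Sigma$. It remains in the hull of $K$ because of holomorphic discs which are created before each smoothing and survive it.

Several ingredients come from elsewhere. The singularities are those of Wahl \cite{W}. The birational maps in section 7 are mutations \cite{ACGK}, and the deformations are related to the extremal neighborhoods in \cite{HTU}. Gluing quotients of Gibbons--Hawking spaces \cite{GH, H, Su} into K\"ahler orbifolds was done for canonical metrics by Spotti \cite{Sp} and Biquard--Rollin \cite{BR}. The use of discs recalls Forn\ae ss's non-Stein increasing union \cite{F}.

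The plan of the paper is the following. Section 2 recalls standard facts. In section 3 we define $X$ and its volume form. Section 4 contains the barrier, and section 5 the proof of theorem \ref{orb}. Section 6 gives a local model with positive Ricci curvature, which is used in section 7 to smooth one singular point. Theorem \ref{main} is proved in section 8.

We use these conventions. We put $dd^c=\sqrt{-1}\partial\overline\partial$, $\Delta f=\mathrm{tr}_\omega dd^cf$ and $x_\pm=\max(\pm x,0)$. The letters $C$ and $c$ denote large and small positive constants which may vary. We write $A\asymp B$ if $cB\leq A\leq CB$. On an orbifold, smoothness and positivity refer to the uniformizing charts.

\section{Preliminary results}

We begin with toric orbifold surfaces; see \cite{A, Fu}. Let $(\xi,\eta)$ be coordinates on $(\C^*)^2$, and set
$$z=(x,y)=(\log|\xi|^2,\log|\eta|^2).$$
A fan is given by an ordered list of vectors $v_i\in\mathbb Z^2$. Our sign convention is that the divisor $D_i$ is reached as $z\to\infty$ in the direction $v_i$. If $v_i$ is not primitive, then $D_i$ has nontrivial isotropy. Adjacent vectors $v_j,v_{j+1}$ give a chart $U_j=\C^2/\Gamma_j$, with coordinates $\zeta=(\zeta_1,\zeta_2)$ satisfying
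\begin{equation}\label{chart}
z=-v_j\log|\zeta_1|^2-v_{j+1}\log|\zeta_2|^2 .
\end{equation}
Its origin is $o_j=D_j\cap D_{j+1}$. Define $m_j\in\R^2$ by $\ip{m_j}{v_j}=\ip{m_j}{v_{j+1}}=1$.

A function $\psi(z)$ is called \emph{admissible} at a point of $U_j$ if $\psi-\ip{m_j}{z}$ extends smoothly near that point. It is \emph{positive} there if the extension is strictly plurisubharmonic. Admissibility means that $e^{-\psi}|d\log\xi\wedge d\log\eta|^2$ is a smooth volume form. The Ricci form of this volume form is $dd^c\psi$. If the $v_i$ are the vertices of a convex polygon with the origin in its interior, the anticanonical bundle is ample, so an everywhere positive $\psi$ exists.

We say that $\psi$ is \emph{negligible} along $D_i$ if, in each chart $U_j$ meeting $D_i$, the function $\psi-\ip{m_j}{z}$ tends to $-\infty$ at the points of $D_i$. By (\ref{chart}), this holds if $\ip{\nabla\psi}{v_{i'}}\leq 1$ for all $i'$ and $\sup\ip{\nabla\psi}{v_i}<1$.

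Let $\Max(a,b)\geq\max(a,b)$ be a regularized maximum \cite[I.5.18]{D}, equal to $\max(a,b)$ when $|a-b|\geq 1$. It preserves convexity, admissibility and positivity. The gradient of $\Max(\psi,\psi')$ is a convex combination of $\nabla\psi$ and $\nabla\psi'$. Near a point of $D_i$ where $\psi$ is admissible and $\psi'$ is negligible, it equals $\psi$.

The next statement is the toric case of Yau's theorem \cite{Y} for orbifolds \cite[section 6.5]{J}.

\begin{theorem}\label{yau}
Consider a compact toric orbifold surface. Let $P$ be a convex polygon whose edges have the $v_i$ as outward normals, and let $p^j$ be the vertex of $P$ belonging to $U_j$. Let $\psi$ be admissible everywhere, with $\int_{\R^2}e^{-\psi}=\mathrm{Area}(P)$. Then there is a smooth convex function $\Phi$ on $\R^2$ such that
$$\det D^2\Phi=e^{-\psi},$$
$\nabla\Phi$ is a diffeomorphism onto the interior of $P$, and each $\Phi-\ip{p^j}{z}$ is smooth and strictly plurisubharmonic on $U_j$.
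\end{theorem}

The form $dd^c\Phi$ is then a K\"ahler metric with moment map $p=(p_1,p_2)=\nabla\Phi$ and Ricci form $dd^c\psi$. We also need three classical results.

\begin{theorem}[Chern--Lu \cite{Lu}]\label{cl}
If $\zeta_1,\zeta_2$ are holomorphic coordinates on a K\"ahler surface with $Ric\geq0$, then $\Delta\log(|d\zeta_1|^2+|d\zeta_2|^2)\geq 0$.
\end{theorem}

\begin{theorem}[\cite{Mc}]\label{mc}
Let $\nu$ be an absolutely continuous probability measure on $\R^2$. If the gradients of two convex functions push $\nu$ forward to the same measure, they agree $\nu$-almost everywhere.
\end{theorem}

\begin{theorem}\label{disc}
{\rm (i) \cite{R}} Let an open disc be holomorphically embedded in a complex surface. Then every smaller concentric disc has a neighborhood biholomorphic to a bidisc, in which it is the central slice.

{\rm (ii) \cite{NW}} Let complex structures $J_t$ converge smoothly to the standard one near the closed bidisc. Then, for small $t$, there are $J_t$-holomorphic maps of the closed disc which converge uniformly to the central slice.
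\end{theorem}

\section{An infinite toric orbifold}

Start with $v_0=(0,-1)$ and $q_0=1$. Write $v_j=(-a_j,h_j)$ and define
\begin{equation}\label{rec}
n_j=a_jq_j-h_j,\qquad v_{j+1}=v_j+n_j(-1,q_j),\qquad q_{j+1}=a_{j+1}+3 .
\end{equation}
Thus $v_1=(-1,0)$, $v_2=(-5,16)$ and $v_3=(-29,208)$. Each $v_{j+1}$ is the image of $v_j$ under a unimodular shear, so it is primitive. For $j\geq1$, put $\kappa_j=h_j/a_j$.

\begin{lemma}\label{arith}
The sequences $q_j$ and $\kappa_j$ increase strictly to infinity. For $j\geq 1$,
$$n_j\geq4,\qquad q_j-1<\kappa_{j+1}<q_j,\qquad a_{j+1}<\kappa_{j+1}^2 .$$
Moreover $m_j=-(q_j,1)/n_j$, and there is $c_j>0$ with $1-\ip{m_j}{v_i}\geq c_j|v_i|$ for all $i\neq j,j+1$.
\end{lemma}
\begin{proof}
For $j\geq1$ we have $n_j=a_j(q_j-\kappa_j)$ and $\kappa_{j+1}=q_j-n_j/(a_j+n_j)$. Also $n_1=4$. Induction gives the monotonicity and the first two inequalities. Next,
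$$a_{j+1}\leq a_j(1+q_j)=a_j(a_j+4)\leq(q_j-1)^2<\kappa_{j+1}^2.$$
The formula for $m_j$ follows from (\ref{rec}). Finally, $\ip{m_j}{v_{i+1}-v_i}=n_i(q_j-q_i)/n_j$. Hence $\ip{m_j}{v_i}$ is maximal exactly for $i=j,j+1$. For large $i$ it equals $a_i(q_j-\kappa_i)/n_j\leq -c|v_i|$.
\end{proof}

Let $X=\bigcup_{j\geq0}U_j$ be the toric orbifold of this fan, and let $X^N=U_0\cup\dots\cup U_{N-1}$. We have $U_0=\C^2$. The curves $D_1,D_2,\dots$ are compact and form an infinite chain. The singular points are the $o_j$ with $j\geq1$.

Fix $j\geq1$ and write $n=n_j$. On $U_j$ we have $\xi=\zeta_1^{a_j}\zeta_2^{a_j+n}$ and $\xi^{q_j}\eta=(\zeta_1\zeta_2)^n$. Thus $\Gamma_j$ contains the group $\{(\gamma,\gamma^{-1}):\gamma^n=1\}$. The functions
\begin{equation}\label{abz}
\alpha=\zeta_1^n,\qquad \beta=\zeta_2^n,\qquad Z=\zeta_1\zeta_2
\end{equation}
identify $U_j$ with $\{\alpha\beta=Z^n\}/\mu_n$. Here $\gamma\in\mu_n$ acts by $(\gamma^{a_j}\alpha,\gamma^{-a_j}\beta,\gamma Z)$. Since $a_j$ is prime to $n$, the action on $\C^3$ is free away from the origin. The monomial $W=\xi^{q_j}\eta=Z^n$ has order $a_i(q_j-\kappa_i)$ along $D_i$. By lemma \ref{arith},
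\begin{equation}\label{pole}
1/W\text{ vanishes along }D_i\text{ for all }i\geq j+2 .
\end{equation}

Next we construct the volume form. Let $l\geq12$ be an absolute constant, which will be fixed in (\ref{l}). Put $k=2l-1$ and
$$\psi_*(x,y)=\log\int_0^{1/2}s^{k-1}e^{-sx-s^{3/2}y}\,ds,\qquad \mathcal R=\{x\geq0,\ 0\leq y\leq x^{3/2}\}.$$

\begin{lemma}\label{model}
The function $\psi_*$ is strictly convex, and it is negligible along every $D_i$. For $y\geq1$,
\begin{equation}\label{up}
e^{-\psi_*}\leq C(x_++y^{2/3})^k\exp\Big(-\frac{x_-}{4y^{2/3}}\Big).
\end{equation}
On $\mathcal R\cap\{x\geq1\}$,
\begin{equation}\label{in}
e^{-\psi_*}\asymp x^k,\qquad 0\leq-\partial_y\psi_*\leq Cx^{-3/2}.
\end{equation}
Also $x^{-k}e^{-\psi_*}\to1/(k-1)!$ in $\mathcal R$ when $x\to\infty$ and $y/x^{3/2}\to0$.
\end{lemma}
\begin{proof}
The Hessian of $\psi_*$ is a covariance matrix of a measure on the curve $\{(-s,-s^{3/2})\}$, so it is positive. The gradient lies in the convex hull of this curve. The pairing of the curve with $v_i$ is $sa_i-s^{3/2}h_i$. This is at most $1/2$ for $i=0,1$, and at most $4a_i/(27\kappa_i^2)<1/2$ for $i\geq2$.

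To get (\ref{up}), put $r=x_++y^{2/3}$ and integrate only over $1/(4r)\leq s\leq1/(2r)$. The remaining assertions follow by the substitution $s=s'/x$.
\end{proof}

For $j\geq 0$, use the coordinates of $U_j$ to define
$$\chi_j=\ip{m_j}{z}+\epsilon_j\log(1+|\zeta|^2).$$
It is positive on $U_j$. Its gradient lies in a small triangle with vertex $m_j$, on which the pairings with $v_j$ and $v_{j+1}$ are at most $1$. By lemma \ref{arith}, we can take $\epsilon_j>0$ so small that the triangle lies in the open negative quadrant and has pairing less than $1$ with every other $v_i$. Then $\chi_j$ is negligible along $D_i$ for $i\neq j,j+1$.

Choose increasing compact sets $K_N\subset X^N$ whose interiors exhaust $X$. Set
$$\psi^0=\psi_*,\qquad \psi^{j+1}=\Max(\psi^j,\chi_j-C_j).$$
By induction, $\psi^N$ is positive on $X^N$ and negligible along $D_i$ for $i>N$. On $\mathcal R$ we have $\chi_j\leq C-cx$ and $\psi_*\geq-k\log(1+x)-C$. Hence we can choose $C_j$ so large that $\psi^{j+1}=\psi^j$ on $\mathcal R$ and on $K_j$. The limit $\psi^\infty$ is positive on $X$.

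Finally, fix a smooth probability density $\varrho$ supported in $[0,1]$, and write
$$\hat f(x,y)=\int f(x+s,y)\varrho(s)\,ds.$$
This is an average over automorphisms, so it preserves admissibility and positivity. The volume form on $X$ will be given by $\psi_\infty=\widehat{\psi^\infty}$.

\section{A barrier for the moment map}

Put $L_0=0$ and $L_j=q_j^{5l}$ for $j\geq1$. Let $g$ be the convex function on $[0,\infty)$ with $g(0)=0$ and slope $\kappa_j$ on $[L_{j-1},L_j]$. The moment polygon of $X$ will be
$$P=\{p_2\geq0,\ p_1\geq g(p_2)\}.$$
Its vertices are $p^j=(g(L_j),L_j)$, and its outward normals are the $v_i$. Let $g_N$ agree with $g$ on $[0,L_N]$ and have slope $\kappa_N$ afterwards.

Fix $N\geq2$. Let $\overline X^N$ be the compactification of $X^N$ given by
$$v_0,\ \dots,\ v_N,\ (0,2h_N),\ (1,0).$$
These vectors are the vertices of a convex polygon around the origin. So there is a function $\overline\chi$ which is positive on all of $\overline X^N$. For large $R$, put $T=R^{11/10}$ and $\epsilon=1/(4h_N)$. Define $\psi=\psi_{N,R}$ to be $\hat f$, where
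$$f=\Max\Big(\Max(\psi^N,\overline\chi-C_R),\ \Max\big(\epsilon(x-R),\epsilon(y-T)\big)\Big).$$
Here $C_R$ is so large that $\overline\chi-C_R\leq\psi^N-1$ on $K_N$ and on $[-R^2,R^2]^2$.

The function $\psi^N$ is negligible along the two new divisors. The two affine functions are negligible along all divisors of $\overline X^N$. Thus $\psi$ is convex and admissible on $\overline X^N$, and $f=\psi^N$ on $K_N$ for large $R$. Since the fan contains $(\pm1,0)$ and $(0,-1)$, we have $|f_x|\leq 1$ and $-f_y\leq1$. Therefore
\begin{equation}\label{der}
|\psi_x|\leq1,\qquad -\psi_y\leq1,\qquad 0\leq\psi_{xx}\leq C,
\end{equation}
\begin{equation}\label{low}
\psi\geq\psi_*-1,\qquad \psi\geq\ip{m_j}{z}-C_j-C\quad(j<N),
\end{equation}
with constants independent of $N$ and $R$. For fixed $N$ and $\delta>0$, and for large $R$, we also have
\begin{equation}\label{same}
\psi=\hat\psi_*\quad\text{on }\mathcal R\cap\{x\leq(1-\delta)R,\ y\leq(1-\delta)T\}.
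\end{equation}

Choose $H>0$ so that the polygon
$$P_{N,R}=\{0\leq p_2\leq H,\ g_N(p_2)\leq p_1\leq HT/R\}$$
has area $\int e^{-\psi}$. We shall see that $H\to\infty$ as $R\to\infty$, so all edges are present. Let $\Phi=\Phi_{N,R}$ be given by theorem \ref{yau}, normalized by $\Phi(0)=0$.

\begin{lemma}\label{far}
Fix $N$ and let $R\to\infty$. Then $H\asymp R^{l+1/2}$. The functions $\tilde\Phi(x,y)=\Phi(Rx,Ty)/(HT)$ have gradients in $[0,1]^2$, and on $[0,1]^2$ they converge uniformly to $x^{k+2}/(k+2)+y^2/2$.
\end{lemma}
\begin{proof}
Consider the densities $R^{-k}e^{-\psi(Rx,Ty)}$. On $(0,1)^2$ they converge to $x^k/(k-1)!$, by (\ref{same}) and lemma \ref{model}. If $x>1$ or $y>1$, they tend to zero because of the affine functions in $f$. If $y<0$, they tend to zero because $\psi(x,y)\geq-x-y-C$ and $T/R\to\infty$. If $x<0<y$, they tend to zero by (\ref{up}), since $R/T^{2/3}$ is a positive power of $R$.

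These densities are log-concave, so the pointwise limit forces a uniform exponential bound. Hence the convergence holds in $L^1$, and $\int e^{-\psi}\asymp R^{k+1}T$. The area of $P_{N,R}$ is $(1+o(1))H^2T/R$. This gives $H^2\asymp R^{k+2}=R^{2l+1}$.

The gradient of any subsequential limit of $\tilde\Phi$ pushes $(k+1)x^kdxdy$ on $[0,1]^2$ to Lebesgue measure on $[0,1]^2$. Theorem \ref{mc} identifies the limit.
\end{proof}

We now carry information from the scale $R$ down to a fixed scale. Put $\theta=6/5$. Fix a smooth function $F>0$ on $\R$ such that
\begin{itemize}
\item $F(s)=10-2s-\sqrt{1+s^2}$ for $s\leq1$;
\item $F(s)$ is a constant multiple of $s^{7/6}$ for $s\geq2$;
\item $sF'\leq\frac76F$ for $s\geq0$.
\end{itemize}
Set $F_1=\theta F-sF'$ and $F_2=\theta F_1-sF_1'$. For $s\leq0$, concavity gives $F-sF'\geq F(0)>0$. Hence $F_1\asymp F$ and $|F_2|\leq CF$ on all of $\R$. We fix $l\geq12$ so that
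\begin{equation}\label{l}
F_2-lF_1\leq-2F .
\end{equation}
Since $F_1>0$, the function $\lambda^\theta F(x/\lambda)$ is strictly increasing in $\lambda>0$. So the relation
\begin{equation}\label{lam}
y=\lambda^\theta F(x/\lambda)
\end{equation}
defines a smooth function $\lambda(x,y)$ above each of these curves. Define $\lambda_1$ by $\lambda_1^\theta F(0)=T/4$, and for a large constant $\lambda_0$ put
$$\Omega_R=\{\lambda_0\leq\lambda\leq\lambda_1\}\cap\{x\leq0\ \text{ or }\ y\leq T/2\}.$$
For $x\geq0$, (\ref{lam}) gives $y\geq cx^{7/6}$. Therefore
\begin{equation}\label{small}
\lambda_1\asymp T^{5/6}=o(R),\qquad x\leq CT^{6/7}=o(R)\ \text{ on }\Omega_R .
\end{equation}

\begin{prop}\label{barrier}
There is $\lambda_0$, independent of $N$, such that for each $N$ and all sufficiently large $R$,
$$\Phi_y\geq\lambda^l-\lambda_0^l\quad\text{on }\Omega_R .$$
\end{prop}
\begin{proof}
Put $w=\Phi_y-\lambda^l$. On the curve $\lambda=\lambda_0$ we have $w\geq-\lambda_0^l$.

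\begin{claim}
For large $R$, $w\geq0$ on the rest of $\partial\Omega_R$, and $\liminf w\geq0$ at infinity in $\Omega_R$.
\end{claim}
\begin{proof}
On the curve $\lambda=\lambda_1$ we have $y\geq cT(1+|x|/\lambda_1)$. The remaining part of the boundary lies in $\{y=T/2,\ x>0\}$. Put $x'=x/R$ and $y'=y/T$. By (\ref{small}), on both parts $y'\geq c_0$ for a fixed $c_0\in(0,1)$, and $|x'|/y'\to0$ uniformly. Convexity and lemma \ref{far} give
$$\frac{\Phi_y}{H}\geq\frac{\tilde\Phi(x',y')-\tilde\Phi(x',0)}{y'}\geq\frac{\tilde\Phi(0,c_0)}{c_0}-\frac{2|x'|}{y'}\geq\frac{c_0}4 .$$
Since $\lambda_1^l\leq R^l=o(H)$, we get $w\geq0$ there.

Now fix $R$ and consider a divergent sequence in $\Omega_R$. We may assume that $x\to-\infty$ and that $\lambda$ converges. Since $F(s)/|s|\to1$ as $s\to-\infty$, the ratio $y/|x|$ tends to $\kappa=\lim\lambda^{1/5}>0$. By monotonicity of $\nabla\Phi$, every limit point of $\nabla\Phi$ along the sequence maximizes $\kappa p_2-p_1$ on $P_{N,R}$. If $\kappa_j<\kappa\leq\kappa_{j+1}$ with $j<N$, such a point has
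$$p_2\geq L_j=q_j^{5l}\geq\kappa^{5l}=\lim\lambda^l.$$
If $\kappa>\kappa_N$, it has $p_2=H\geq\lambda_1^l$.
\end{proof}

It remains to exclude an interior minimum of $w$. We use $(x,\mu)$ as local coordinates, where $\mu=\Phi_y$. Put $E=e^{-\psi}$. The form $p_1dx-yd\mu=d(\Phi-y\mu)$ is closed, so $\partial_\mu p_1=-y_x$. The Monge--Amp\`ere equation says that $\partial_xp_1=Ey_\mu$. Hence
\begin{equation}\label{leg}
y_{xx}+Ey_{\mu\mu}+E_y\,y_\mu^2=0 .
\end{equation}
Define $\bar y(x,\mu)$ by $\bar y(x,\lambda^l)=\lambda^\theta F(x/\lambda)$. If $w$ has an interior minimum with value $-d$, then $y(x,\mu)\leq\bar y(x,\mu+d)$ nearby, with equality at the point. So (\ref{leg}) gives, at that point,
$$\mathcal L:=\bar y_{xx}+E\bar y_{\mu\mu}+E_y\,\bar y_\mu^2\geq0.$$
Put $s=x/\lambda$ and $b=-\psi_y$. Using $\mu\partial_\mu=l^{-1}\lambda\partial_\lambda$ and (\ref{l}), we compute
\begin{equation}\label{L}
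\begin{aligned}
\lambda^{-\theta}\mathcal L&=\lambda^{-2}F''+\frac{E}{l^2\lambda^{2l}}\big(F_2-lF_1+b\lambda^\theta F_1^2\big)\\
&\leq\lambda^{-2}F''+\frac{E}{l^2\lambda^{2l}}\big(-2F+b\lambda^\theta F_1^2\big).
\end{aligned}
\end{equation}
We show that this is negative when $\lambda\geq\lambda_0$ and $\lambda_0$ is large. Note that $F''=-(1+s^2)^{-3/2}$ for $s\leq1$.

\emph{Case 1: $x\geq\lambda^{9/10}$.} Here $y\leq C(\lambda+x)^\theta\leq Cx^{4/3}$, so the point lies in $\mathcal R$. By (\ref{small}) and (\ref{same}), the estimates (\ref{in}) hold for $\psi$. Thus $by\leq Cx^{-1/6}$, and
$$b\lambda^\theta F_1^2\leq C\,by\,F\leq F.$$
If $s\leq1$, both terms in (\ref{L}) are negative. If $s\geq1$, then $F''\leq CF$ and $E\geq c\lambda^k=c\lambda^{2l-1}$. So (\ref{L}) is at most $(C\lambda^{-2}-c\lambda^{-1})F<0$.

\emph{Case 2: $x\leq\lambda^{9/10}$.} Here $s\leq1$ and $y\asymp\lambda^{6/5}(1+|s|)$. By (\ref{up}) and (\ref{low}),
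$$E\leq C\lambda^{9k/10}(1+|s|)^{2k/3}e^{-c(s_-)^{1/3}}\leq C\lambda^{9k/10}(1+|s|)^{-5}.$$
Also $b\leq1$ by (\ref{der}). Since $\frac9{10}k-2l+\frac65=\frac3{10}-\frac l5<-2$, we obtain
$$\lambda^{-\theta}\mathcal L\leq\big(-c\lambda^{-2}+C\lambda^{3/10-l/5}\big)(1+|s|)^{-3}<0 .$$

All constants in the two cases are independent of $N$ and $R$. This proves the proposition.
\end{proof}

Choose $R_N\to\infty$ fast enough for everything above, and so that the corresponding $H$ tends to infinity. From now on we write $\psi_N$, $\Phi_N$, $P_N$, and $\omega_N=dd^c\Phi_N$. For large $N$, we have $\psi_N=\psi_\infty$ on any given compact subset of $X$, and $P_N$ agrees with $P$ on any given bounded set.

\begin{cor}\label{cone}
Given $A$ and $x_1$, there is $C$ such that, for all large $N$,
$$\partial_y\Phi_N>A\quad\text{on }\{x\leq x_1,\ y\geq C(1+|x|)\}.$$
\end{cor}
\begin{proof}
Fix $\lambda\geq\lambda_0$ with $\lambda^l-\lambda_0^l>A$. For large $N$, the part of the curve (\ref{lam}) with $x\leq x_1$ lies in $\Omega_{R_N}$. It lies below $y=C(1+|x|)$, and $\partial_y\Phi_N$ is increasing in $y$.
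\end{proof}

\section{Construction of the complete metric on the orbifold}

In this section, constants do not depend on $N$, and $N$ is large.

\begin{lemma}\label{trap}
Given $z_1=(x_1,y_1)$ and $A$, there is a set $\mathcal C\subset\R^2$, independent of $N$, with
$$\int_{\mathcal C}(1+|z|^3)e^{-\psi_N}\leq C,$$
and with the following property. If $p^*=\nabla\Phi_N(z_1)$ and $p=\nabla\Phi_N(z)$ satisfy
\begin{equation}\label{cond}
p_2\leq A,\qquad 0<2(p_2^*-p_2)\leq p_1^*-p_1,
\end{equation}
then $z\in\mathcal C$.
\end{lemma}
\begin{proof}
Monotonicity gives $\ip{z-z_1}{p^*-p}\leq0$. So (\ref{cond}) implies $x\leq x_1+\frac12(y_1-y)_+$. By corollary \ref{cone}, $z$ lies in
$$\mathcal C=\{y\leq y_1,\ x\leq x_1+\tfrac12(y_1-y)\}\cup\{x\leq x_1,\ y_1\leq y\leq C'(1+|x|)\}$$
for a suitable $C'$. On the first set, $\ip{m_0}{z}=-x-y\geq c|z|-C$. On the second set, $\ip{m_j}{z}\geq c|z|-C$ if we choose $j$ with $q_j>C'$. Now apply (\ref{low}).
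\end{proof}

\begin{lemma}\label{c0}
The sequence $\nabla\Phi_N(z_0)$ is bounded for every $z_0\in\R^2$. The Legendre transforms $\Phi_N^*$ are uniformly bounded on every compact subset of $P$.
\end{lemma}
\begin{proof}
Suppose that $|\nabla\Phi_N(z_0)|\to\infty$ along a subsequence. By corollary \ref{cone}, we can fix $\tau>0$ so that $\partial_y\Phi_N>2$ at $z_1=z_0+(1,\tau)$. Put $p^*=\nabla\Phi_N(z_1)$. The gradients have nonnegative components, and
$$\ip{p^*}{(1,\tau)}\geq\ip{\nabla\Phi_N(z_0)}{(1,\tau)}.$$
So $|p^*|\to\infty$. Since $p_1^*\geq g_N(p_2^*)$ and $\kappa_j\to\infty$, it follows that $p_1^*\to\infty$ and $p_2^*/p_1^*\to0$.

Fix any $d>0$. For large $N$ in the subsequence, the rectangle $[0,d]\times[0,1]$ lies in $P_N$, and its points satisfy (\ref{cond}) with $A=1$. The Monge--Amp\`ere equation then gives $d\leq\int_{\mathcal C}e^{-\psi_N}\leq C$. As $\mathcal C$ does not depend on $d$, this is a contradiction.

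Next let $P'=P\cap\{p_1\leq A\}$. This is a compact polygon, and we take $A$ so large that it contains every $\nabla\Phi_N(0)$. By corollary \ref{cone}, we can fix $z_1$ so that $p_2^*$ is as large as we wish for all large $N$. Since $\kappa_2>3$, we have $p_1^*\geq3p_2^*-C$. So we may assume that (\ref{cond}) holds throughout $P'$, after enlarging the constant in its first inequality. Hence
$$\int_{P'}|\nabla\Phi_N^*|^3dp\leq\int_{\mathcal C}|z|^3e^{-\psi_N}dz\leq C.$$
Morrey's inequality bounds the oscillation of $\Phi_N^*$ on $P'$. Finally, $\Phi_N^*$ vanishes at $\nabla\Phi_N(0)$.
\end{proof}

\begin{prop}\label{conv}
A subsequence of $\omega_N$ converges smoothly on compact subsets of $X$ to a K\"ahler metric $\omega=dd^c\Phi_\infty$ with $\det D^2\Phi_\infty=e^{-\psi_\infty}$.
\end{prop}
\begin{proof}
Fix $j$ and put $\varphi_N=\Phi_N-\ip{p^j}{z}$ on $U_j$. Constants may now depend on $j$. Define $e_1,e_2\in\R^2$ by $\log|\zeta_a|^2=\ip{e_a}{z}$. These vectors point along the two edges of $P$ at $p^j$. Applying lemma \ref{c0} at $p^j$ and $p^j+\delta e_a$, for a small fixed $\delta>0$, we get
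\begin{equation}\label{grow}
\varphi_N\geq\delta\log(1+|\zeta|^2)-C .
\end{equation}
The function $\varphi_N$ is increasing in $|\zeta_1|$ and $|\zeta_2|$, and $\Phi_N$ is locally bounded on $\R^2$. So $\varphi_N$ is also uniformly bounded above on compact subsets of $U_j$.

Let $\tau=|d\zeta_1|^2+|d\zeta_2|^2$, measured with $\omega_N$, and set
$$G=\log\tau+\log(1+|\zeta|^2)-B\varphi_N .$$
We check that $G\to-\infty$ at $\overline X^N\setminus U_j$ if $B$ is a large constant. Consider a divisor in this complement, with vector $v$ and local defining function $s$. The $\zeta_a$ are monomials in which $s$ has exponent $O(|v|)$. So this divisor contributes at most $C|v|\log|s|^{-2}$ to the first two terms of $G$. It contributes $d_v\log|s|^{-2}$ to $\varphi_N$, where $d_v=\max_{p\in P_N}\ip{p-p^j}{v}$. It suffices to see that $d_v\geq c|v|$. This is clear for the two new divisors and for $v_i$ with $i<j$. For $i\geq j+2$ it follows from
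$$\ip{p^{j+1}-p^j}{v_i}=(L_{j+1}-L_j)\,a_i(\kappa_i-\kappa_{j+1}).$$

Thus $G$ attains its maximum in $U_j$. Since $\psi_N$ is convex, $Ric(\omega_N)\geq0$. By theorem \ref{cl},
$$\Delta G\geq\tau(1+|\zeta|^2)^{-2}-2B.$$
At the maximum point we therefore have $G\leq C+3\log(1+|\zeta|^2)-B\varphi_N$. If also $B\delta\geq3$, then $G\leq C$ by (\ref{grow}).

So $\tau$ is locally bounded, and $\omega_N$ is locally bounded below by a fixed metric. The volume form is locally independent of $N$, so $\omega_N$ is also bounded above. The Evans--Krylov estimate \cite{Wa} and Schauder estimates bound all derivatives of $\varphi_N$. A diagonal argument finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{orb}]
The Ricci form of $\omega$ is $dd^c\psi_\infty>0$. To prove completeness, we show that $\sqrt{1+p_1}$ is Lipschitz and proper on $X$.

On $\overline X^N$, put $f=\partial_x\Phi_N\geq0$ and $Q=\partial_x^2\Phi_N$. Both are smooth functions, and $Q$ is a constant multiple of $|\nabla f|^2$. Differentiating the Monge--Amp\`ere equation once and twice in $x$, and using Cauchy--Schwarz, we find
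$$\Delta f=-\partial_x\psi_N,\qquad \Delta\log Q\geq-\frac{\partial_x^2\psi_N}{Q}.$$
These extend by continuity to all points where $Q>0$. At a maximum of $Q/(1+f)$, (\ref{der}) gives
$$0\geq\Delta\log\frac{Q}{1+f}\geq-\frac CQ-\frac1{1+f}+\frac{Q}{(1+f)^2}.$$
Hence $Q\leq C(1+f)$ everywhere. In the limit, $|\nabla p_1|^2\leq C(1+p_1)$ on $X$.

For properness, consider points $z_i$ of the open orbit at which $p_1$ is bounded. We may assume that $p(z_i)=\nabla\Phi_\infty(z_i)$ converges to some $\bar p\in P$. Choose $j$ so that $\bar p$ lies on no edge other than the two at $p^j$. For small $\delta$ and large $i$, the points $p(z_i)+\delta e_a$ lie in a fixed compact subset of $P$. By lemma \ref{c0}, $\Phi_\infty^*$ is bounded there. It is also nonnegative, since $\Phi_\infty(0)=0$. Convexity gives
$$\delta\log|\zeta_a|^2=\delta\ip{e_a}{z_i}\leq\Phi_\infty^*(p(z_i)+\delta e_a)-\Phi_\infty^*(p(z_i))\leq C .$$
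So the points stay in a compact subset of $U_j$. Since the open orbit is dense, $p_1$ is proper.
\end{proof}

\section{A local model with positive Ricci curvature}

Fix $n\geq4$. For $t=\varepsilon^{2n}\geq0$, let $V_t=\{\alpha\beta=Z^n+t\}\subset\C^3$. Let $Z_1,\dots,Z_n$ be the roots of $Z^n+t$, and put $d_{ii'}=|Z_i-Z_{i'}|$. There is a unique real function $w$ on $V_t$ such that
$$|\alpha|^2=\prod_i(r_i+w),\qquad|\beta|^2=\prod_i(r_i-w),\qquad r_i=\big(w^2+|Z-Z_i|^2\big)^{1/2}.$$
Define
$$u_t=\sum_ir_i,\qquad \phi_t=u_t^2+\sum_{i\neq i'}d_{ii'}^2\log(r_i+r_{i'}+d_{ii'}).$$
Both functions are invariant under $\mu_n$. In the coordinates (\ref{abz}) on $V_0$, we have $u_0=\frac n2|\zeta|^2$ and $\phi_0=u_0^2$.

For $t>0$, the functions $w$ and $r_i$ are smooth on $V_t$, and $dd^cu_t$ is the Ricci flat Gibbons--Hawking metric \cite{GH,H}. Indeed, $u_t$ is the Legendre transform in $w$ of the function $\sum_i(w\log(r_i+w)-r_i)$. This function is harmonic in $(w,Z)\in\R^3$, and its $w$-derivative is $\log|\alpha|^2$. On functions of $(w,Z)$, the Laplacian of the metric is
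\begin{equation}\label{lap}
\Delta=\Big(\sum_i\frac1{r_i}\Big)^{-1}\Delta_{\R^3}.
\end{equation}

\begin{lemma}\label{local}
There is $\rho_0>0$ such that, for all $t\geq0$, the form $dd^c(u_t-\phi_t)$ is a K\"ahler metric with $Ric>0$ on $\{u_t\leq\rho_0\}\subset V_t$.
\end{lemma}
\begin{proof}
We use two elementary identities in $\R^3$. The second is familiar from Fock's expansion for the helium atom. For $i\neq i'$,
$$\Delta_{\R^3}(r_ir_{i'})=\frac{3r_i}{r_{i'}}+\frac{3r_{i'}}{r_i}-\frac{d_{ii'}^2}{r_ir_{i'}},\qquad\Delta_{\R^3}\log(r_i+r_{i'}+d_{ii'})=\frac1{r_ir_{i'}} .$$
Together with $\Delta_{\R^3}r_i^2=6$ and (\ref{lap}), they give $\Delta\phi_t=6u_t$.

Consider the total space of the family, with coordinates $(\alpha,\beta,Z,\varepsilon)$, and remove the origin. On this space the fibers are smooth, and $u_t$, $\phi_t$ are smooth functions. Give the coordinates the weights $(n,n,2,1)$. Then $u_t$ is homogeneous of degree $2$, and $\phi_t$ is homogeneous of degree $4$ up to a function of $\varepsilon$. The set $\{u_t=1\}$ is compact. Hence, with respect to $dd^cu_t$ and uniformly in $t$,
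$$|\nabla^mu_t|+|\nabla^mdd^c\phi_t|\leq C_mu_t^{1-m/2},\qquad m=0,1,2 .$$
So $dd^c(u_t-\phi_t)$ is positive where $u_t$ is small. Its Ricci form is
$$-dd^c\log\big(1-6u_t+\det(dd^c\phi_t)\big)=6\,dd^cu_t+O(u_t),$$
where the determinant is taken with respect to $dd^cu_t$.
\end{proof}

The next lemma makes an orbifold metric agree with the central fiber of this model.

\begin{lemma}\label{normal}
Let $\varphi$ be a potential for a K\"ahler metric with $Ric>0$ near $o_j\in U_j$, where $j\geq1$. Rescale $\zeta_1,\zeta_2$ suitably and add a constant to $\varphi$. Then $\varphi$ can be changed in an arbitrarily small ball so that $\varphi=u_0-\phi_0$ near $o_j$, and $dd^c\varphi$ remains a K\"ahler metric with $Ric>0$.
\end{lemma}
\begin{proof}
The group $\Gamma_j$ contains $(\gamma,\gamma^{-1})$ for all $\gamma\in\mu_n$, where $n\geq4$. It does not fix $\zeta_1\zeta_2$. So the only invariant monomials in $\zeta,\bar\zeta$ of degree at most three are $1$, $|\zeta_1|^2$ and $|\zeta_2|^2$. We may thus assume that $\varphi=u_0+f$ with $f=O(|\zeta|^4)$.

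Take a radial cutoff $0\leq\chi\leq1$ which vanishes for $|\zeta|\leq\delta^2$ and equals $1$ for $|\zeta|\geq\delta$, with $|\zeta|^m|\nabla^m\chi|\leq C/|\log\delta|$ for $1\leq m\leq4$. Replace $\varphi$ by $u_0+\chi f-(1-\chi)\phi_0$. On $\{|\zeta|\leq\delta\}$, the new metric is $dd^cu_0+O(\delta^2)$. As $\delta\to0$, its Ricci form there is
$$\chi\,Ric(dd^c\varphi)|_{\zeta=0}+6(1-\chi)\,dd^cu_0+o(1),$$
which is positive.
\end{proof}

\section{Smoothing one singular point}

Let $\mathcal D_j=\bigcup_{i>j}D_i$. Note that $o_j\in\mathcal D_j$.

\begin{definition}
For $j\geq1$, a $j$-th stage is a K\"ahler orbifold $X_j$ with $Ric>0$ and the following properties. Its underlying smooth orbifold is obtained from $X$ by replacing small disjoint balls about $o_1,\dots,o_{j-1}$, which miss $o_0$ and $\mathcal D_j$, with compact manifolds. Moreover:
\begin{itemize}
\item[(a)] A neighborhood of $\mathcal D_j$ in $X_j$ is biholomorphic to a neighborhood of $\mathcal D_j$ in $X$, by a map preserving each $D_i$ with $i>j$.
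\item[(b)] There is a complex curve $\Sigma_j\subset X_j$ through $o_0$, homeomorphic to $S^2$ and smooth away from $o_j$. It meets $\mathcal D_j$ only at $o_j$, and it corresponds to $D_j$ under the map in (a).
\end{itemize}
\end{definition}

The orbifold $X_1=X$, with $\Sigma_1=D_1$, is a first stage.

\begin{prop}\label{step}
Let $X_j$ be a $j$-th stage. Let $\mathcal N$ be a neighborhood of $D_{j+1}$, and let $\mathbb B\subset\mathcal N$ be a small ball about $o_j$. Then there is a $(j+1)$-th stage $X_{j+1}$, obtained by changing the topology only inside $\mathbb B$, such that:
\begin{itemize}
\item outside $\mathcal N$, the complex structure and the metric are unchanged;
\item outside $\mathbb B$, they are as close as we wish to those of $X_j$ in the $C^\infty$ topology;
\item outside $\mathbb B$, the curve $\Sigma_{j+1}$ equals $\Sigma_j\cup D_{j+1}$, and the remaining part of $\Sigma_{j+1}$ is an annulus of modulus at least $1$.
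\end{itemize}
\end{prop}
\begin{proof}
We use (a) to work in $X$. Write $D=D_{j+1}$, $o=o_j$ and $n=n_j$. Let $J$ be the complex structure and $\omega$ the metric of $X_j$.

\emph{Step 1: a potential near $D$.} The curve $D$ contracts to the toric singularity of the cone spanned by $v_j$ and $v_{j+2}$. Let $\mathcal U\Subset\mathcal N$ be the preimage of a small contractible Stein neighborhood of this point. It meets no toric divisors except $D_j$, $D$ and $D_{j+2}$. Toric singularities are rational \cite{Fu}, so $H^1(\mathcal U,\mathcal O)=0$. Also $H^2(\mathcal U,\R)=\R$, and $D_{j+2}\cdot D\neq0$.

Hence, for some real number $c'$, the current $\omega-c'[D_{j+2}]$ is cohomologous to zero on $\mathcal U$ and has a global potential $\varphi$. Thus $\omega=dd^c\varphi$ on $\mathcal U\setminus D_{j+2}$. Near $D_{j+2}$, the function $\varphi$ is the sum of a smooth function and a constant multiple of $\log|s|^2$, where $s$ is a monomial defining $D_{j+2}$.

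Rescaling $\zeta_1,\zeta_2$ is a toric automorphism. So by lemma \ref{normal}, we may assume that $\varphi=u_0-\phi_0$ on $\mathbb B_4$. Here $\mathbb B_i=\{u_0<i\rho\}\Subset\mathbb B\cap\mathcal U$ and $4\rho<\rho_0$.

\emph{Step 2: the complex structure away from $o$.} Let $\C^*$ act by $\tau\cdot(\xi,\eta)=(\tau\xi,\tau^{-q_j}\eta)$. The action fixes $W$. In the chart (\ref{abz}), it sends $(\alpha,\beta,Z)$ to $(\tau^{-1}\alpha,\tau\beta,Z)$.

Choose a smooth function $\sigma$ on $X_j\setminus\{o\}$ which equals $1$ near $D\setminus\{o\}$, and which vanishes near $D_j\setminus\{o\}$ and outside a compact subset of $\mathcal U$. The set $S=\mathrm{supp}(d\sigma)\setminus\mathbb B_1$ is compact. It misses $D_j\cup D$ and the singular points. By (\ref{pole}), $1/W$ is holomorphic near $S$. For small $t>0$, define near $S$
$$\Theta_0(p)=(1+t/W)^{\sigma}\cdot p,\qquad\Theta_1(p)=(1+t/W)^{\sigma-1}\cdot p ,$$
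where $W$ and $\sigma$ are evaluated at $p$. As $t\to0$, both maps converge smoothly to the identity. Since $W$ is invariant, $\Theta_0$ is the composition of $\Theta_1$ with the holomorphic map $p\mapsto(1+t/W)\cdot p$.

On $X_j\setminus\mathbb B_1$, define
$$J_t=\Theta_0^*J=\Theta_1^*J\ \text{ near }S,\qquad J_t=J\ \text{ off }S.$$
The two definitions agree, because $\Theta_0$ is holomorphic wherever $\sigma$ is locally constant. Thus $J_t$ is integrable, and $J_t\to J$ smoothly.

Put $\omega_t=dd^c_{J_t}\varphi$ near $S$ and $\omega_t=\omega$ off $S$. This form is smooth across $D_{j+2}$. Indeed, $\Theta_0$ multiplies the monomial $s$ by a smooth function tending to $1$. So $\varphi-\varphi\circ\Theta_0$ is smooth and tends smoothly to zero, and near $S$
$$\omega_t=\Theta_0^*\omega+dd^c_{J_t}(\varphi-\varphi\circ\Theta_0).$$
Hence $\omega_t$ is a closed form of type $(1,1)$ for $J_t$, and $\omega_t\to\omega$ smoothly.

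\emph{Step 3: filling in.} On the shell $\mathbb B_4\setminus\mathbb B_1$, define
$$G_t=\big((1+t/W)^{1-\sigma}\alpha,\ (1+t/W)^{\sigma}\beta,\ Z\big)\in V_t/\mu_n .$$
Near $D_j$ this is $((W+t)/\beta,\beta,Z)$, and near $D$ it is $(\alpha,(W+t)/\alpha,Z)$. So $G_t$ is smooth, and it converges smoothly to the inclusion of the shell in $\C^3/\mu_n$. It is holomorphic for $J_t$. This is clear off $S$. Near $S$, its last two components are $(\beta,Z)\circ\Theta_0$, and $(\beta,Z)$ are coordinates on $V_t$ there.

For small $t$, the map $G_t$ is therefore a biholomorphism from a slightly smaller shell onto an open subset of the smooth manifold $V_t/\mu_n$. The hypersurface $G_t(\partial\mathbb B_2)$ is a small perturbation of $\{u_t=2\rho\}$. It bounds a compact region contained in $\{u_t<3\rho\}$. We define $X_{j+1}$ by gluing this region to $X_j\setminus\mathbb B_2$ by means of $G_t$.

On the inserted region we use the metric $dd^c(u_t-\phi_t)$. On the shell we replace $\varphi$ by
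$$\varphi+\chi\big((u_t-\phi_t)\circ G_t-\varphi\big),$$
where $\chi$ is a fixed cutoff equal to $1$ on $\mathbb B_3$ and supported in $\mathbb B_4$. The added term tends smoothly to zero. The result is a closed $(1,1)$-form on $X_{j+1}$. On the inserted region it is K\"ahler with $Ric>0$, by lemma \ref{local}. Elsewhere the new K\"ahler structure differs from the old one only on a fixed compact set, where it converges smoothly as $t\to0$. So it is K\"ahler with $Ric>0$ for small $t$.

\emph{Step 4: conditions (a) and (b).} The formula for $\Theta_1$ makes sense on a neighborhood of $\mathcal D_{j+1}$. Indeed, $\sigma=1$ near $o_{j+1}$, and $1/W$ vanishes on the rest of $\mathcal D_{j+1}$ by (\ref{pole}). This map is a local biholomorphism from $J_t$ to $J$, and it fixes $\mathcal D_{j+1}$ pointwise. So it is injective on a smaller neighborhood. This gives (a).

Near $\Sigma_j\cup D$ we have $J_t=J$, and $G_t$ preserves $Z$. So $(\Sigma_j\cup D)\setminus\mathbb B_2$ is completed to a curve $\Sigma_{j+1}$ by the part of $\{Z=0,\ \alpha\beta=t\}/\mu_n$ in the inserted region. This part is an annulus whose modulus tends to infinity as $t\to0$. Since $\Theta_1$ is the identity near $o_{j+1}$, condition (b) holds.
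\end{proof}

\section{Completion of the proof of theorem \ref{main}}

Let $K$ be a small closed ball about the smooth point $o_0\in X$, disjoint from $\mathcal D_1$. All changes below take place outside $K$. The next lemma supplies the discs.

\begin{lemma}\label{discs}
Let $X_j$ be a $j$-th stage containing $K$. There is a local biholomorphism $\iota$ from a neighborhood of the closed bidisc into $X_j\setminus(\mathcal D_{j+1}\cup\{o_j\})$ with the following properties. The disc $\iota(\cdot,0)$ has its boundary in the interior of $K$, and it passes within distance $2^{-j-1}$ of every point of $\Sigma_j\setminus K$.
\end{lemma}
\begin{proof}
Remove from $\Sigma_j$ a small closed disc about $o_0$, contained in the interior of $K$. What remains is an orbifold disc whose only cone point is $o_j$. The group $\Gamma_j$ acts faithfully on the corresponding coordinate axis. Vector bundles over a disc are equivariantly trivial for such a group of rotations. So a tubular neighborhood of the orbifold disc is diffeomorphic, as an orbifold, to $\C^2/\Gamma_j$. We choose it disjoint from $\mathcal D_{j+1}$.

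The universal orbifold cover of this neighborhood is a smooth complex surface. In it, the orbifold disc lifts to an embedded holomorphic disc, and $o_j$ has a single preimage. Apply theorem \ref{disc}(i) to a slightly smaller disc whose boundary still projects into the interior of $K$. The slices near the central one, other than the central one itself, avoid the preimage of $o_j$. A thin bidisc around such a slice, shrunk slightly, projects to the required map.
\end{proof}

By section 5, there is a smooth proper function $f\geq0$ on $X$ with bounded gradient. After cutting off in small disjoint balls, we may assume that $f$ is constant near each singular point. This multiplies the gradient bound by at most an absolute constant.

We construct stages $X_1=X,X_2,X_3,\dots$, together with holomorphic discs $\delta_j$ in $X_{j+1}\setminus\mathcal D_{j+1}$. Suppose that $X_j$ and $\delta_1,\dots,\delta_{j-1}$ are given. Take $\iota$ from lemma \ref{discs}. Choose a neighborhood $\mathcal N$ of $D_{j+1}$ which lies within distance $1$ of $D_{j+1}$ in the original metric of $X$. We also require it to miss $K$, the earlier discs, and the regions inserted earlier. Choose the ball $\mathbb B$ about $o_j$ so small that $f$ is constant on it and that it misses the image of the closed bidisc under $\iota$.

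Now apply proposition \ref{step}, and extend $f$ as a constant over the new region. If the perturbation outside $\mathbb B$ is small enough, two further properties hold.
\begin{itemize}
\item The bound for $|\nabla f|$ increases by a factor of at most $1+2^{-j}$.
\item By theorem \ref{disc}(ii), there is a holomorphic disc $\delta_j$ in $X_{j+1}\setminus\mathcal D_{j+1}$ which is uniformly close to $\iota(\cdot,0)$. Its boundary lies in $K$, and it passes within distance $2^{-j}$ of every point of $\Sigma_j\setminus K$, in the metric of $X_j$.
\end{itemize}

The neighborhoods $\mathcal N$ form a locally finite family, so the construction is eventually stationary on each compact set. The limit is a smooth connected noncompact K\"ahler surface $M$ with $Ric>0$. The function $f$ is proper on $M$ and has bounded gradient. Hence $M$ is complete. Every $\delta_j$ is a holomorphic disc in $M$, because the later steps do not touch it.

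The curves $\Sigma_j$ also stabilize on compact sets, to a closed smooth complex curve $\Sigma\subset M$. It is an increasing union of discs, so it is simply connected and noncompact. It contains infinitely many disjoint annuli of modulus at least $1$, each separating $o_0$ from the end. By Gr\"otzsch's inequality, $\Sigma$ is biholomorphic to $\C$.

Let $h$ be a continuous plurisubharmonic function on $M$. By the maximum principle, $h\leq\max_Kh$ on each $\delta_j$. A point of $\Sigma\setminus K$ lies on $\Sigma_j$ for all large $j$, and the metric near it is eventually fixed. So it is a limit of points of the discs $\delta_j$. Therefore
$$h\leq\max_Kh\quad\text{on }\Sigma .$$
Taking for $h$ the modulus of a holomorphic function, we get $\Sigma\subset\widehat K$. A subharmonic function on $\C$ which is bounded above is constant, so every such $h$ is constant on $\Sigma$. This applies in particular to the real and imaginary parts of a holomorphic function. Theorem \ref{main} is proved. \qed

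\end{document}
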